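\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{\left\|#1\right\|_{\T}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\title[Simplices with prescribed edge lengths]{Simplices with independently prescribed edge lengths in positive density subsets of $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

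\begin{document}

\begin{abstract}
Bulinski proved that a positive density subset of $\Z^d$, $d\ge5$, contains every tree of a given size whose squared edge lengths are large multiples of a fixed integer. We prove the analogous statement for complete graphs, in bounded codimension. If $d\ge k+8$ and $B\subset\Z^d$ has positive upper Banach density, then $B$ contains a congruent copy of \emph{every} $k$-simplex whose squared edge lengths are divisible by $q$ and whose altitudes exceed $N_0$. Neither $q$ nor $N_0$ depends on the shape of the simplex, and $q$ depends on $B$ only through its density. Earlier results of Magyar and of Lyall, Magyar, Newman and Woolfitt treat the dilates of one fixed simplex and need $d\ge 2k+3$. Our theorem would be false for $d\le k+2$. It is deduced from a mean ergodic theorem for multiple averages over lattice simplices.
\end{abstract}

\maketitle

\section{Introduction}

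\subsection{Combinatorial results}

Write $d^*(B)$ for the upper Banach density of $B\subset\Z^d$. Magyar \cite{Ma08} proved that if $d\ge5$ and $d^*(B)>0$, then all large multiples of some integer are squared distances between points of $B$. This theorem has been extended in two directions.

\begin{thm}[Bulinski \cite{Bu}]\label{thm:bulinski}
Let $d\ge5$, $m\ge 2$ and $\epsilon>0$. There is an integer $q$ such that each $B\subset\Z^d$ with $d^*(B)>\epsilon$ admits an $N_0$ with the following property. If the edges of a tree with $m$ vertices are labelled by multiples of $q$ exceeding $N_0$, then its vertices can be mapped injectively into $B$ so that each label is the squared length of its edge.
\end{thm}

\begin{thm}[Magyar \cite{Ma09} for $d\ge2k+5$; Lyall, Magyar, Newman and Woolfitt \cite{LMNW}]\label{thm:dilates}
Let $d\ge2k+3$, let $\Delta\subset\Z^d$ be the vertex set of a $k$-simplex, and let $d^*(B)>0$. There is an integer $q$ such that $B$ contains a congruent copy of $q\sqrt N\,\Delta$ for all integers $N\ge N_0(B,\Delta)$.
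\end{thm}

All simplices in this paper are nondegenerate. In Theorem~\ref{thm:bulinski} the lengths are independent, but the graph has no cycles. In Theorem~\ref{thm:dilates} the graph is complete, but only one parameter varies, and the dimension must be about twice that of the simplex. We remove both restrictions. The following special case shows that all the distances among $k+1$ points can be prescribed separately.

\begin{prop}[Nearly regular simplices]\label{prop:regular}
Let $d\ge k+8$ and $\epsilon>0$. There is an integer $q$ such that, if $d^*(B)>\epsilon$ and $N$ is large enough, then for any multiples $t_{ab}$ of $q$ with $|t_{ab}-N|\le N/(2k)$ there are $x_0,\dots,x_k\in B$ with
$$\|x_a-x_b\|^2=t_{ab}\qquad(0\le a<b\le k).$$
\end{prop}

The \emph{altitudes} of a simplex are the distances from each vertex to the affine span of the others. Put
$$d(1)=5,\qquad d(k)=k+6\quad(2\le k\le5),\qquad d(k)=k+8\quad(k\ge6).$$
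Here is our main result.

\begin{thm}\label{thm:main}
Let $k\ge1$, $d\ge d(k)$ and $\epsilon>0$. There is a positive integer $q=q(\epsilon,k,d)$ such that each $B\subset\Z^d$ with $d^*(B)>\epsilon$ admits an $N_0$ with the following property. If a Euclidean $k$-simplex has all squared edge lengths in $q\Z$ and all altitudes at least $N_0$, then $B$ contains a congruent copy of its vertex set.
\end{thm}

No relation is assumed between the sizes of the edges, and they may be arbitrarily large compared with the altitudes. The bound $d(k)$ is smaller than $2k+3$ for all $k\ge4$. In Appendix~\ref{sec:examples} we show that $d\ge k+3$ is necessary, and that it is not enough to assume that the edges, or even all their nonzero integer combinations, are long.

There is a reason for the factor $2$ in Theorem~\ref{thm:dilates}. If all edges have length about $\lambda$, a heuristic count gives $\lambda^{d-2k}$ ways to complete a lattice copy of a facet to a lattice copy of the simplex. For $d<2k$ one therefore cannot expect to move one vertex at a time, as in Bourgain's Euclidean theorem \cite{Bo} and its extension to distance graphs \cite{LM}. The recent power-saving density bound of Lott, Magyar and Ponagandla \cite{LMP}, which finds some similar copy of a fixed simplex, assumes $d\ge4k+8$. The local-global principle for representations of quadratic forms has a similar history: Hsia, Kitaoka and Kneser \cite{HKK} needed $d\ge2k+3$, and bounded codimension was reached, under suitable local hypotheses, by Ellenberg and Venkatesh \cite{EV} (see \cite{ELMW} for codimension three). Theorem~\ref{thm:main} can be read as a density counterpart of these results, although we do not use them.

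Simplices can also be glued together without increasing the dimension.

\begin{mydef}[Trees of simplices]
A \emph{tree of $M$ $k$-simplices} is a set $V=V_1\cup\dots\cup V_M$ in which each $V_t$ is identified with the vertex set of a Euclidean $k$-simplex and, for $t\ge2$, meets $V_1\cup\dots\cup V_{t-1}$ in exactly one point. It is \emph{$(q,N)$-admissible} if all these simplices have squared edge lengths in $q\Z$ and altitudes at least $N$. Following \cite{Bu}, a \emph{locally isometric embedding} is an injection $\iota:V\to\Z^d$ that is isometric on each $V_t$.
\end{mydef}

\begin{thm}\label{thm:trees}
Let $k,M\ge1$, $d\ge d(k)$ and $\epsilon>0$. There is a positive integer $q=q(\epsilon,k,M,d)$ such that each $B\subset\Z^d$ admits an $N_0$ with the following property. Every $(q,N_0)$-admissible tree $V$ of $M$ $k$-simplices has a locally isometric embedding $\iota$ with
$$d^*\Big(\bigcap_{v\in V}(B-\iota(v))\Big)>d^*(B)^{|V|}-\epsilon .$$
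\end{thm}

Taking $M=1$, and $\epsilon^{k+1}$ in place of $\epsilon$, gives Theorem~\ref{thm:main}. Taking $k=1$ recovers Theorem~\ref{thm:bulinski}. We have not determined the optimal codimension.

\begin{question}
Does Theorem~\ref{thm:main} hold for all $d\ge\max(5,k+3)$?
\end{question}

\subsection{Ergodic results}

A \emph{system} is a measure preserving action $T$ of $\Z^d$ on a probability space $(X,\mu)$. We write $T^hf=f\circ T^h$. For an integer $Q\geq 1$, the action $h\mapsto T^{Qh}$ is denoted by $T^Q$, and its invariant $\sigma$-algebra by $\cI_Q$.

By Furstenberg's correspondence principle \cite{Fu}, in the form stated in \cite{Bu}, for each $B\subset\Z^d$ there are an ergodic system and a set $\widetilde B\subset X$ such that $\mu(\widetilde B)=d^*(B)$ and $d^*(\bigcap_{h\in F}(B-h))\ge\mu(\bigcap_{h\in F}T^{-h}\widetilde B)$ for all finite $F\subset\Z^d$. So Theorem~\ref{thm:trees} follows from a recurrence theorem.

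\begin{thm}\label{thm:recurrence}
Let $k,M\ge1$, $d\ge d(k)$ and $\epsilon>0$. There is a positive integer $q$ such that, for each ergodic system and each measurable $B\subset X$, there is an $N_0$ with the following property. Every $(q,N_0)$-admissible tree $V$ of $M$ $k$-simplices has a locally isometric embedding $\iota$ with
$$\mu\Big(\bigcap_{v\in V}T^{-\iota(v)}B\Big)>\mu(B)^{|V|}-\epsilon .$$
\end{thm}

The main step is Theorem~\ref{thm:mean}, a multiple version of the spherical mean ergodic theorem of \cite{Bu}. We average over a specially built family of lattice copies of the simplex. A small part of the Gram matrix is subtracted and realized explicitly in five coordinates. The remainder is realized in $k+3$ coordinates, by vectors about which we know nothing. Four of the explicit coordinates sort the vertices into four classes, so that two applications of Cauchy--Schwarz eliminate three quarters of the vertices. The others are eliminated one at a time, by multiplying blocks of four of the remaining coordinates by quaternions. There are about $k/4$ such blocks, which is just enough. The fifth explicit coordinate carries free variables, and these eventually take the place of the unknown vectors.

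Splitting a simplex into a smaller one and a subset of a box is an idea of Frankl and R\"odl \cite{FR}. We also use concatenation \cite{TZ,PP,KKL}, and the degree lowering method of Peluse and Prendiville \cite{Pe,PP}, which Frantzikinakis \cite{Fr} brought into ergodic theory. We prove the versions that we need.

\section{Tools from number theory}

Let $e(t)=e^{2\pi it}$ and $[H]=\{1,\dots,H\}$. We write $\tn{t}$ for the distance from $t$ to $\Z$, and $\tn{\theta}$ for the maximum over the coordinates of $\theta\in\T^m$. The \emph{content} of an integer vector or matrix is the greatest common divisor of its entries; \emph{primitive} means of content $1$. For an odd prime $p$ let $S^m_p=\{x\in\Z^m:\|x\|=p\}$. Recall that $|S^m_p|\asymp p^{m-2}$ for $m\ge4$, and that $p^{-1}S^m_p$ equidistributes on the unit sphere for $m\ge5$ \cite{Po}.

\begin{thm}[Magyar {\cite[Lemma 1]{Ma07}}; see also {\cite[Section 2]{Hu}}]\label{thm:kloosterman}
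Let $m\ge4$. Uniformly in odd primes $p$ and $\theta\in\R^m$,
$$p^{2-m}\sum_{x\in S^m_p}e(\theta\cdot x)=\sum_{r\le p}\sum_{a\in\Z^m}K_p(r,a)\,\Psi(r\theta-a)\,\Omega\big(p(\theta-a/r)\big)+O(p^{-1/4}).$$
Here $\Psi$ is bounded and supported in $[-\frac14,\frac14]^m$, and $\Omega$ is the Fourier transform of a multiple of surface measure on the unit sphere. Also $|K_p(r,a)|\ll r^{-5/4}\gcd(r,p)^{1/2}r_2^{1/2}$, where $r_2$ is the largest power of $2$ dividing $r$.
\end{thm}

\begin{lemma}\label{lem:sphere}
Let $m\ge4$ and $\eta>0$. There is a positive integer $Q_\eta$ such that, for every $\delta>0$ and all sufficiently large primes $p$,
$$\big|\E_{x\in S^m_p}e(\theta\cdot x)\big|\le\eta\quad\text{whenever }\tn{Q_\eta\theta}>\delta .$$
\end{lemma}

\begin{proof}
For each $r$ at most one $a$ contributes. The term $r=p$ is $O(p^{-3/4})$, and $\sum_r r^{-5/4}r_2^{1/2}$ converges. So for a suitable $r_0=r_0(\eta)$ the terms with $r>r_0$ contribute at most $\eta/2+o(1)$ to the average. Let $Q_\eta=r_0!$. If $\tn{Q_\eta\theta}>\delta$ and $r\le r_0$, then $\|\theta-a/r\|>\delta/Q_\eta$. As $\Omega$ vanishes at infinity, the remaining terms tend to zero uniformly.
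\end{proof}

A real symmetric $k\times k$ matrix $G$ is called \emph{integral} if $c^\top Gc\in\Z$ for all $c\in\Z^k$. Its least eigenvalue is denoted by $w(G)$. The next lemma is classical.

\begin{lemma}\label{lem:mordell}
There is a positive integer $q_0=q_0(k)$ such that, for every positive definite integral $G$, the matrix $q_0^2G$ is the Gram matrix of $k$ vectors in $\Z^{k+3}$.
\end{lemma}

\begin{proof}
By the Hasse--Minkowski theorem, $G$ is the Gram matrix of $k$ vectors in $\Q^{k+3}$. These lie in a lattice that is maximal among the lattices in $\Q^{k+3}$ on which $\|x\|^2$ is an integer. Such maximal lattices form one genus, and hence finitely many isometry classes \cite[\S\S102--103]{OM}. Let $q_0$ clear the denominators of a representative of each class.
\end{proof}

\begin{lemma}[Random similarities]\label{lem:similarity}
Let $m\ge5$ and $\delta>0$. For $x\in S^m_p$ put $W_x=p^2I-2xx^\top$, and let $U=W_xW_{x'}$ with $x,x'$ independent and uniform in $S^m_p$. Then $U^\top U=p^8I$, and $U^\top$ has the same law as $U$. If $p$ is large enough, then:
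\begin{enumerate}
\item[(a)] for each primitive matrix $Y$ with $m$ rows, $UY$ is primitive with probability at least $1-\delta$;
\item[(b)] each nonzero linear functional on real $m\times m$ matrices vanishes at $U$ with probability at most $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $W_x$ is symmetric and $W_x^2=p^4I$. This gives the first assertions, and shows that the content of $W_xY$ divides $p^4$. Take a column $a$ of $Y$ that is nonzero modulo $p$. Then $W_xa\equiv-2(x\cdot a)x$ is nonzero modulo $p$ unless $p\mid x\cdot a$. By Lemma~\ref{lem:sphere}, for any $\eta>0$ and large $p$ this has probability
$$\frac1p\sum_{t\bmod p}\E_x e(t\,a\cdot x/p)\le\eta+\frac1p\#\{t\bmod p:\tn{Q_\eta ta/p}\le\eta\}\le3\eta+\frac1p .$$
Applying this twice proves (a).

Suppose that (b) fails for infinitely many $p$, and let $\varphi\neq0$ be a limit point of the offending functionals, normalized to have norm $1$. By equidistribution, the function $\varphi\big((I-2xx^\top)(I-2x'x'^\top)\big)$ vanishes on a subset of positive measure of the product of two unit spheres. Being analytic, it vanishes identically. But the reflections span the symmetric matrices, since the coordinate reflections add up to $(m-2)I$, and products of two symmetric matrices span all matrices. Hence $\varphi=0$, a contradiction.
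\end{proof}

\section{Box averages}

From now on, functions on probability spaces are bounded in modulus by $1$, and a \emph{measure} on $\Z^d$ is a finitely supported probability measure. We write $\widehat\sigma(\theta)=\E_{h\sim\sigma}e(\theta\cdot h)$, $\cC f=\overline f$ and $\Delta_hf=f\cdot T^h\overline f$. For a list $\mathbf h=(h_1,\dots,h_s)$, let $\Delta_{\mathbf h}=\Delta_{h_1}\cdots\Delta_{h_s}$.

\begin{mydef}
For a list of measures $\boldsymbol\sigma=(\sigma_1,\dots,\sigma_s)$ with $s\geq1$, put
$$[f]_{\boldsymbol\sigma}=\E\int\Delta_{\mathbf h-\mathbf h'}f\,d\mu,$$
where the $h_l$ and $h_l'$ are independent with law $\sigma_l$.
\end{mydef}

This is symmetric in the $\sigma_l$, and for a second list $\boldsymbol\kappa$ we have
\begin{equation}\label{eq:recursion}
[f]_{\boldsymbol\sigma,\boldsymbol\kappa}=\E_{\mathbf h,\mathbf h'\sim\boldsymbol\kappa}[\Delta_{\mathbf h-\mathbf h'}f]_{\boldsymbol\sigma}.
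\end{equation}
For a single measure, $[f]_\sigma=\|\E_{h\sim\sigma}T^hf\|_2^2$ is the integral of $|\widehat\sigma|^2$ against the spectral measure of $f$. It follows that $0\le[f]_{\boldsymbol\sigma}\le1$, that $[f]_{\boldsymbol\sigma}^2\le[f]_{\boldsymbol\sigma,\kappa}$ for any $\kappa$, and that
\begin{equation}\label{eq:monotone}
|\widehat\sigma|^2\le|\widehat{\sigma'}|^2+\eta\quad\Longrightarrow\quad[f]_{\sigma,\boldsymbol\kappa}\le[f]_{\sigma',\boldsymbol\kappa}+\eta .
\end{equation}
Let $\rho_{H,b}$ be the law of $tb$ for $t$ uniform in $[H]$. Then
\begin{equation}\label{eq:progression}
|\widehat{\rho_{H,b}}(\theta)|\le\frac1{2H\tn{\theta\cdot b}},\qquad|\widehat{\rho_{H,b}}(\theta)|^2\ge1-2\pi H\tn{\theta\cdot b}.
\end{equation}
Let $\beta_H$ be uniform on $[H]^d$. By \eqref{eq:progression}, $|\widehat{\beta_H}|^2\le|\widehat{\beta_{H'}}|^2+\eta$ once $H$ is large in terms of $H'$ and $\eta$. So \eqref{eq:monotone} shows that
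$$\mathcal U_s(f):=\inf_{H_1,\dots,H_s}[f]_{\beta_{H_1},\dots,\beta_{H_s}}$$
is also the limit as $\min H_l\to\infty$. It is the $2^s$-th power of the Host--Kra seminorm \cite{HK}.

By an \emph{eigenfunction} we mean a function $\chi$ of modulus $1$ with $T^h\chi=e(\theta\cdot h)\chi$ for all $h$; its \emph{eigenvalue} is $\theta\in\T^d$. In an ergodic system the eigenvalue determines $\chi$ up to a scalar. Moreover, by the mean ergodic theorem and Wiener's lemma, $\mathcal U_2(f)$ is then the sum of the squares of the atoms of the spectral measure of $f$. Hence
\begin{equation}\label{eq:U2}
\mathcal U_2(f)\le\max_\chi\Big|\int f\chi\,d\mu\Big|^2 .
\end{equation}

\begin{lemma}[Box inequality]\label{lem:box}
Let $\xi=(\xi_1,\dots,\xi_s)$ be independent random variables with finite range. Let $F_\xi$ and $\phi_{1,\xi},\dots,\phi_{s,\xi}$ be functions on a probability space, where $\phi_{l,\xi}$ does not depend on $\xi_l$. Then
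$$\Big|\E\int F_\xi\prod_{l}\phi_{l,\xi}\Big|^{2^s}\le\E\int\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}F_{\xi^\omega},$$
where $\xi^0,\xi^1$ are independent copies of $\xi$ and $\xi^\omega=(\xi_l^{\omega_l})_l$. If $F_\xi=T^{h_1(\xi_1)+\dots+h_s(\xi_s)}f$, the right side is $[f]_{\boldsymbol\sigma}$, where $\sigma_l$ is the law of $h_l(\xi_l)$.
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz $s$ times. The $l$-th application duplicates $\xi_l$ and removes all copies of $\phi_l$.
\end{proof}

The following concatenation lemma and its proof are modelled on \cite{KKL}.

\begin{lemma}\label{lem:concat}
For each $s$ there are $C,J,s'$, depending only on $s$ and $d$, with the following property. Let $\tau$ be a random variable with finite range, let $\tau_1,\dots,\tau_J$ be independent copies of it, and let $\sigma_{1,\tau},\dots,\sigma_{s,\tau}$ be measures depending on $\tau$. Then
$$\big(\E[f]_{\sigma_{1,\tau},\dots,\sigma_{s,\tau}}\big)^C\le\E[f]_{\sigma_1^*,\dots,\sigma_{s'}^*},$$
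where each $\sigma_t^*$ is a convolution of $d^2$ measures $\sigma_{l,\tau_\nu}$ with the same $l=l(t)$ and distinct $\nu$. The choice of indices depends only on $s$ and $d$.
\end{lemma}

\begin{proof}
Let $\boldsymbol\kappa_\tau$ be a list of $t\ge0$ measures, and let $\tau'$ be an independent copy of $\tau$. We first show that
\begin{equation}\label{eq:concat}
\big(\E[f]_{\sigma_\tau,\boldsymbol\kappa_\tau}\big)^{2\cdot4^t}\le\E[f]_{\sigma_\tau*\sigma_{\tau'},\boldsymbol\kappa_\tau,\boldsymbol\kappa_{\tau'}} .
\end{equation}
Write $[f]_{\sigma_\tau,\boldsymbol\kappa_\tau}=\int fF_\tau$, where $F_\tau$ is the mean of the product of the other $2^{t+1}-1$ factors. The square of $\E\int fF_\tau$ is at most $\E\int F_\tau\overline{F_{\tau'}}$. This is an average over differences $h,h'$ coming from $\sigma_\tau,\sigma_{\tau'}$, and over $2t$ differences $u_l^1-u_l^0$ coming from the two lists. Two of the factors are $T^h\overline f$ and $T^{h'}f$. Every other factor is shifted by at least one of the $u_l^1-u_l^0$, so after we translate the integrand by $\sum_lu_l^0$ it is free of some $u_l^0$. Lemma~\ref{lem:box} and Jensen's inequality bound the $4^t$-th power by $\E[\Delta_{h-h'}f]_{\boldsymbol\kappa_\tau,\boldsymbol\kappa_{\tau'}}$, which is the right side of \eqref{eq:concat}. (For $t=0$ this last step is an identity.)

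Next, divide the measures into $u$ active and any number of passive ones. We claim that a power of $\E[f]$ is bounded by the mean, over independent copies of $\tau$, of a box average in which every measure is either a passive one evaluated at some copy, or the convolution of an active one at two distinct copies. This is trivial for $u=0$. For $u\ge1$, apply \eqref{eq:concat} to the last active measure. Fix $\tau'$, and use \eqref{eq:recursion} to move the $u-1$ remaining active measures with index $\tau'$ into the function. Apply the case $u-1$ in the variable $\tau$, treating the new convolution as passive, and undo \eqref{eq:recursion} with the help of Jensen's inequality. Then fix all the copies of $\tau$ and apply the case $u-1$ in the variable $\tau'$. This proves the claim.

With all measures active, the claim gives twofold convolutions. Applying it again, with the tuple of copies as the new random variable, gives fourfold convolutions, and so on. Surplus convolution factors can be dropped by \eqref{eq:monotone}.
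\end{proof}

\section{Random lattice simplices}

Fix $k$ and $d\ge d(k)$; implied constants may depend on both. Define $\ell\in\{0,1,2\}$ by $d(k)=k+4+2\ell$, and put
$$n=d-2\ell\ge k+4,\qquad g=\lfloor n/4\rfloor .$$
Then $2^\ell(g+1)\ge k+1$. So we can give each vertex $a\in\{0,\dots,k\}$ a \emph{colour} $\gamma(a)\in\{0,1\}^\ell$, with $\gamma(0)=0$ and no colour used more than $g+1$ times.

Identify $\Z^d$ with $\Z^n\times\Z[\sqrt{-1}]^\ell$, and call the last $\ell$ factors \emph{planes}. The first $4g$ coordinates form $g$ \emph{blocks}, each identified with the quaternions with integer coordinates. Let $E_l$ be the $d\times n$ matrix that keeps the $l$-th block and puts zero elsewhere.

Choose primes $p_1<p_2<\cdots$, all $\equiv1\pmod8$, so that Lemma~\ref{lem:similarity} holds for $p_i$ with $\delta=2^{-i}$ in both dimensions $d$ and $n$. Let $U_i$ and $U_i'$ be the corresponding random $d\times d$ and $n\times n$ matrices, all independent. Given $j\ge1$, put
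$$A=U_1U_2\cdots U_j,\qquad A'=U_j'\cdots U_2'U_1',\qquad P=(p_1\cdots p_j)^4 .$$
Both matrices multiply lengths by $P$. We use a product of many factors so that, whatever accuracy is required later, it can be obtained from boundedly many of them, independently of $j$.

For $i\le j$, factor $A=A_{\le i}A_{>i}$ and $A'=A'_{>i}A'_{\le i}$ in the obvious way. To \emph{resample $A$ at level $i$} is to form $d^2$ matrices $A^{(\nu)}=A^{(\nu)}_{\le i}A_{>i}$, where the $A^{(\nu)}_{\le i}$ are independent copies of $A_{\le i}$. We resample $A'$ in the same way.

\begin{lemma}\label{lem:resample}
There are positive integers $K_i$ and $C_j$, depending only on $i$ and $j$ respectively, such that the following hold when $A$ and $A'$ are resampled at a level $i\le j$.
\begin{enumerate}
\item[(a)] If $b\in\Z^d$ has content $c\geq1$, then with probability $1-O(2^{-i})$ the vectors $A^{(\nu)}b$ generate a group containing $cK_i\Z^d$.
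\item[(b)] For each $l\le g$ there is a primitive $\alpha_l\in\Z^d$, determined by $A'_{>i}$, such that with probability $1-O(2^{-i})$ there are integers $c_\nu$ with
$$\sum_\nu|c_\nu|\le C_j,\qquad\sum_\nu c_\nu E_lA'^{(\nu)}=K_i\,\alpha_le_n^\top .$$
Here $e_n$ is the last standard basis vector of $\Z^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:similarity}(b), applied to $U_i$ with the other factors fixed, $A_{\le i}$ lies in a given proper subspace of matrices with probability at most $2^{-i}$. So its $d^2$ copies span all matrices with probability at least $1-d^22^{-i}$. There are finitely many outcomes, so in that case they generate a group containing $K_i$ times every integer matrix, for a suitable $K_i$. The same applies to $A'_{\le i}$.

By Lemma~\ref{lem:similarity}(a), $A_{>i}b$ has content $c$ with probability at least $1-2^{-i}$. This gives (a). Likewise $E_lA'_{>i}$ is primitive with probability at least $1-2^{-i}$. In that case its Smith normal form provides $u\in\Z^n$ such that $\alpha_l=E_lA'_{>i}u$ is primitive; otherwise let $\alpha_l=e_1$. Writing $K_iue_n^\top$ as an integer combination of the copies of $A'_{\le i}$ gives the identity in (b). For fixed $j$ there are finitely many cases, whence the bound $C_j$.
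\end{proof}

For each $j$ we now fix a prime $p>p_j$ with $p\equiv1\pmod8$, and let $z_1,\dots,z_g$ be uniform in $S^4_p$. By Lemma~\ref{lem:sphere}, $p$ can be taken so large that for every homomorphism $\vartheta$ from the integer quaternions to $\T$, and every $\eta\in\{1,\frac12,\dots,\frac1j\}$,
\begin{equation}\label{eq:block}
|\E\,e(\vartheta(z_l))|\le\eta\quad\text{unless}\quad\tn{Q_\eta\vartheta(1)}\le\frac1{jC_j}.
\end{equation}
Let $D$ be the $n\times n$ matrix that multiplies the $l$-th block on the left by $z_l$, and the last $n-4g$ coordinates by $p$. It multiplies lengths by $p$.

Fix a primitive Gaussian integer $\varpi$ of modulus $pP$. Fix Gaussian primes $\pi_1,\pi_2,\dots$ lying over distinct rational primes $\equiv5\pmod8$. For $l\le\ell$ let $\zeta_l$ be the product over $i\le j$ of a random choice of $\pi_i$ or $\overline{\pi_i}$. Then $Z=|\zeta_l|^2$ is not random, and $\varpi$ times any subproduct of $\zeta_l$ is primitive.

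Let $G$ be integral with $w(G)$ large in terms of $j$, and put $R=\lfloor w(G)^{1/4}\rfloor$. Let $y_0,\dots,y_k,r_1,\dots,r_\ell$ be uniform in $[R]$. All the random choices made so far are independent. Consider the matrix
$$G'=G-\mathbf y\mathbf y^\top-Z\sum_{l\le\ell}r_l^2\,\boldsymbol\gamma_l\boldsymbol\gamma_l^\top,\qquad\mathbf y=(y_a-y_0)_{a=1}^k,\quad\boldsymbol\gamma_l=(\gamma_l(a))_{a=1}^k .$$
It is integral, and it is positive definite because the subtracted part has norm at most $k(1+2Z)R^2$. By Lemma~\ref{lem:mordell} there are $u_1',\dots,u_k'\in\Z^{n-1}$ with Gram matrix $q_0^2G'$; fix one choice for each $G'$. Put $u_0'=0$, $u_a=(u_a',\,q_0(y_a-y_0))\in\Z^n$, and
\begin{equation}\label{eq:simplex}
v_a=A\Big(DA'u_a,\ \big(q_0\varpi\zeta_lr_l\gamma_l(a)\big)_{l\le\ell}\Big)\in\Z^d .
\end{equation}
Then $v_0=0$, and $v_1,\dots,v_k$ have Gram matrix
$$P^2\cdot q_0^2p^2P^2\Big(G'+\mathbf y\mathbf y^\top+Z\sum_lr_l^2\boldsymbol\gamma_l\boldsymbol\gamma_l^\top\Big)=q_j^2G,\qquad q_j:=q_0pP^2 .$$
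Note that the unknown vectors $u_a'$ depend only on $G$, the $y$'s and the $r$'s. We shall study the averages
$$\cA_{j,G}(f_1,\dots,f_k)=\E\prod_{a=1}^kT^{v_a}f_a .$$

\section{Seminorm control and exponential sums}

It is essential that the constants in this section depend neither on $j$ nor on the system.

\begin{prop}\label{prop:seminorm}
Let $1\le m\le k$. There is $s\ge2$ such that for every $\epsilon>0$ there are $c>0$ and $j_0$ with the following property. In any system, if $j\ge j_0$ and
$$\limsup_{w(G)\to\infty}\|\cA_{j,G}(f_1,\dots,f_k)\|_2\ge\epsilon,$$
then $\mathcal U_s(f_m)\ge c$.
\end{prop}

\begin{proof}
Write $f=f_m$. The constants $c_1,c_2,\ldots>0$ depend only on $\epsilon,k,d$. There are $G$ with $w(G)$ arbitrarily large for which, with $f_0=\overline{\cA_{j,G}(f_1,\dots,f_k)}$,
$$\E\int\prod_{a=0}^kT^{v_a}f_a\,d\mu\ge\epsilon^2/2 .$$

\emph{Step 1: eliminating the other vertices.} Choose distinct vertices $a_1,\dots,a_{g'}\ne m$, with $1\le g'\le g$, that include all the other vertices of colour $\gamma(m)$. Let $i\le j$ be a level, to be chosen in Step 3. Factor $\zeta_l=\zeta_l^{\le}\zeta_l^{>}$, where $\zeta_l^\le$ is the product of the first $i$ factors. Condition on all the random choices except $\zeta_1^\le,\dots,\zeta_\ell^\le$ and $z_1,\dots,z_{g'}$. By \eqref{eq:simplex}, each $v_a$ is then a constant plus one term for each of these variables.

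The term involving $\zeta_l^\le$ is the same for all vertices $a$ with $\gamma_l(a)\ne\gamma_l(m)$. Translate the integrand so as to cancel this common term, for each $l\le\ell$, and the $z_l$-term of $v_{a_l}$, for each $l\le g'$. Every factor other than $f$ is now free of at least one variable. Lemma~\ref{lem:box} and Jensen's inequality give
$$c_1\le\E[f]_{\kappa_1,\dots,\kappa_\ell,\sigma_1,\dots,\sigma_{g'}} .$$
Here $\kappa_l$ is the conditional law of $A$ applied to the point $q_0\varpi\zeta_lr_l$ of the $l$-th plane, and $\sigma_l$ is the conditional law of $AE_lDA'(u_m-u_{a_l})$. The last vector is linear in $z_l$. So by \eqref{eq:block}, for $\eta\in\{1,\frac12,\dots,\frac1j\}$,
\begin{equation}\label{eq:sigma}
|\widehat{\sigma_l}(\theta)|\le\eta\quad\text{unless}\quad\tn{Q_\eta\,\theta\cdot AE_lA'(u_m-u_{a_l})}\le\frac1{jC_j}.
\end{equation}

\emph{Step 2: removing the unknown vectors.} The $\kappa_l$ do not depend on $A'$. Move them into the function by \eqref{eq:recursion}, and apply Lemma~\ref{lem:concat} to the $\sigma_l$ with $\tau=A'_{\le i}$. We get
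$$c_2\le\E[f]_{\boldsymbol\kappa,\sigma_1^*,\dots,\sigma_{s_1}^*},$$
where $c_2$ and $s_1$ do not depend on $i$. Each $\sigma_t^*$ is the convolution of the $d^2$ versions of one $\sigma_l$, $l=l(t)$, obtained by resampling $A'$ at level $i$. The last coordinate of $u_m-u_{a_l}$ is $q_0Y_l$, where $Y_l=y_m-y_{a_l}$. Hence, outside an event of probability $O(2^{-i})$, Lemma~\ref{lem:resample}(b) and \eqref{eq:sigma} show that for all $t$ and $\theta$
$$|\widehat{\sigma_t^*}(\theta)|\le\eta\quad\text{unless}\quad\tn{\theta\cdot h_t}\le1/j,\qquad h_t:=Q_\eta K_iq_0\,Y_{l(t)}\,A\alpha_{l(t)} .$$
By \eqref{eq:progression}, $|\widehat{\sigma_t^*}|^2\le|\widehat{\rho_{L,h_t}}|^2+\eta+2\pi L/j$ for any $L$. Thus \eqref{eq:monotone} gives
\begin{equation}\label{eq:step2}
\E[f]_{\boldsymbol\kappa,\rho_{L,h_1},\dots,\rho_{L,h_{s_1}}}\ge c_2-O(2^{-i}+\eta+L/j).
\end{equation}
The vectors $u_a'$ no longer appear.

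\emph{Step 3: averaging over the free variables.} Put $Y_{g'+l}=r_l$ for $l\le\ell$. The left side of \eqref{eq:step2} is the mean of
$$\int\prod_{\omega\in\{0,1\}^{s_1+\ell}}\cC^{|\omega|}T^{h(\omega)}f\,d\mu,\qquad h(\omega)=\sum_{l=1}^{g'+\ell}Y_l\,Ab_l(\omega).$$
For $l\le g'$ we have $b_l(\omega)=Q_\eta K_iq_0\big(\sum_{t:l(t)=l}\omega_tn_t\big)\alpha_l$, where the $n_t$ are independent differences of two uniform elements of $[L]$. For $l\le\ell$, the vector $b_{g'+l}(\omega)$ is $\omega_{s_1+l}$ times the point $q_0\varpi\zeta_l^>(\zeta_l^\le-\widetilde\zeta_l^{\le})$ of the $l$-th plane, where $\widetilde\zeta_l^\le$ is an independent copy of $\zeta_l^\le$. The vectors $b_l(\omega)$ are independent of $A$ and of the $Y$'s.

Outside an event of probability $O(2^{-i}+1/L)$, these $\ell$ points and all nonempty subsums of the $n_t$ are nonzero. Now fix $i,L,\eta$ in terms of $\epsilon$, and take $j$ large, so that the probability of this event and the error in \eqref{eq:step2} add up to at most $c_2/2$. Off the exceptional event, for each $\omega\ne0$ we can choose $l_\omega$ such that $b_\omega:=b_{l_\omega}(\omega)\ne0$. On it, put $b_\omega=e_1$. The content of $b_\omega$ is at most a constant $C=C(\epsilon)$. Indeed $\alpha_l$ and $\varpi\zeta_l^>$ are primitive, and the content of $\xi\xi'$ divides $|\xi'|^2$ when $\xi,\xi'$ are Gaussian integers with $\xi$ primitive.

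Given $y_m$, the $Y_l$ are independent and uniform on intervals of length $R$. Fix $H$, and let $t_\omega$, for $\omega\ne0$, be independent and uniform in $[H]$. Adding $\sum_{\omega:l_\omega=l}t_\omega$ to each $Y_l$ changes the mean by $O(H/R)$. After doing so, translate the integrand by $-\sum_\omega t_\omega Ab_\omega$. The factor indexed by $\omega\ne0$ becomes free of $t_\omega$, and the factor indexed by $0$ is $f$ shifted by $-\sum_\omega t_\omega Ab_\omega$. When $R$ is large enough, Lemma~\ref{lem:box} gives
\begin{equation}\label{eq:step3}
c_3\le\E[f]_{(\rho_{H,Ab_\omega})_{\omega\ne0}} .
\end{equation}
This inequality does not involve $G$, so it holds for every $H$.

\emph{Step 4: passing to all of $\Z^d$.} Apply Lemma~\ref{lem:concat} to \eqref{eq:step3} with $\tau=A_{\le i'}$. We get $c_4\le\E[f]_{\rho_1^*,\dots,\rho_{s_2}^*}$, with $c_4$ independent of the level $i'$. Each $\rho_t^*$ is the convolution of the measures $\rho_{H,A^{(\nu)}b_\omega}$ for one $\omega$, where $A$ is resampled at level $i'$. By Lemma~\ref{lem:resample}(a) we can fix $i'=i'(\epsilon)$ so that, outside an event of probability $c_4/4$, each of these families $(A^{(\nu)}b_\omega)_\nu$ generates a group containing $K\Z^d$, where $K=C!\,K_{i'}$.

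Let $\beta'_{H'}$ be uniform on $K[H']^d$, and let $\eta'=c_4/(4s_2)$. If $|\widehat{\rho_t^*}(\theta)|>\eta'$, then $\tn{\theta\cdot A^{(\nu)}b_\omega}\le1/(2H\eta')$ for all $\nu$. Off the exceptional event, this gives $\tn{K\theta}=O_{j,\epsilon}(1/H)$. Hence $|\widehat{\rho_t^*}|^2\le|\widehat{\beta'_{H'}}|^2+\eta'$ once $H$ is large in terms of $H'$, $j$ and $\epsilon$. By \eqref{eq:monotone}, the box average of $f$ along $s_2$ copies of $\beta'_{H'}$ is at least $c_4/2$, for every $H'$. Along $s=s_2+1\ge2$ copies it is therefore at least $c_4^2/4$.

Finally, the law of the difference of two samples from $\beta'_{H'}$ is pointwise at most $K^d$ times the corresponding law for $\beta_{KH'}$. Since $s\ge2$, the box average is, by \eqref{eq:recursion}, a mean of nonnegative terms over any one of the differences. Replacing the measures one at a time gives
$$[f]_{\beta_{KH'},\dots,\beta_{KH'}}\ge K^{-ds}c_4^2/4 .$$
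Let $H'\to\infty$.
\end{proof}

\begin{prop}\label{prop:exponential}
For every $\epsilon>0$ there are $Q$ and $j_0$ with the following property. If $j\ge j_0$, $\theta_1,\dots,\theta_k\in\T^d$ and
$$\limsup_{w(G)\to\infty}\Big|\E\,e\Big(\sum_{a=1}^k\theta_a\cdot v_a\Big)\Big|\ge\epsilon,$$
then $Q\theta_a=0$ for all $a$.
\end{prop}

\begin{proof}
Take $G$ for which the sum has modulus at least $\epsilon/2$, and fix $\eta\le\epsilon/4$ with $1/\eta\in\Z$. Averaging over $z_1$ first and using \eqref{eq:block}, we see that
$$\Big\|Q_\eta\sum_a\theta_a\cdot AE_1A'u_a\Big\|_\T\le\frac1{jC_j}$$
with probability at least $\epsilon/4$. Resample $A'$ at level $i$. By Jensen's inequality, this holds for all the $A'^{(\nu)}$ at once with probability at least $c=(\epsilon/4)^{d^2}$. For a suitable $i=i(\epsilon)$, Lemma~\ref{lem:resample}(b) now shows that with probability at least $c/2$
$$\Big\|\sum_a(y_a-y_0)\varphi_a\Big\|_\T\le\frac1j,\qquad\varphi_a:=Q_\eta K_iq_0\,\theta_a\cdot A\alpha_1\in\T .$$
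The $\varphi_a$ take finitely many values, and they are independent of the $y$'s and of $G$. Fix $m$ and condition on everything except $y_m$. By equidistribution of the multiples of $\varphi_m$, the conditional probability of the last inequality is at most $2/j+1/\operatorname{ord}(\varphi_m)+o(1)$ as $R\to\infty$, where $1/\infty=0$. So for $j\ge16/c$, the order of $\varphi_m$ is at most $8/c$ with probability at least $c/4$.

Thus there is $Q_1=Q_1(\epsilon)$ such that $Q_1\theta_m\cdot A\alpha_1=0$ with probability at least $c/4$. Resample $A$ at level $i'$. The equation holds for all the $A^{(\nu)}$ with probability at least $(c/4)^{d^2}$. For a suitable $i'=i'(\epsilon)$ this event meets the event in Lemma~\ref{lem:resample}(a) with $b=\alpha_1$. Hence $Q_1K_{i'}\theta_m=0$.
\end{proof}

\section{Simplicial mean ergodic theorem}

\begin{thm}\label{thm:mean}
For every $\epsilon>0$ there are positive integers $Q$ and $j$ with the following property. In any ergodic system, if $\E(f_m\mid\cI_Q)=0$ for some $m$, then
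$$\limsup_{w(G)\to\infty}\|\cA_{j,G}(f_1,\dots,f_k)\|_2\le\epsilon .$$
\end{thm}

\begin{proof}
Passing to the factor generated by the $f_a$, we may assume that $T$ acts continuously on a compact metric space. Let $x\sim\mu$, and let $(v_a)$ and $(v_a')$ be independent copies of \eqref{eq:simplex}. Call a measure $\lambda$ on $X^{2k}$ a \emph{$j$-joining} if it is a weak limit, along a sequence with $w(G)\to\infty$, of the laws of
$$(T^{v_1}x,\dots,T^{v_k}x,T^{v_1'}x,\dots,T^{v_k'}x).$$
It is invariant under the diagonal action, and its marginals are $\mu$. Approximation by continuous functions shows that, along the sequence,
$$\lambda(f_1,\dots,f_{2k}):=\int f_1\otimes\dots\otimes f_{2k}\,d\lambda=\lim\int\cA_{j,G}(f_1,\dots,f_k)\,\cA_{j,G}(f_{k+1},\dots,f_{2k})\,d\mu .$$
It suffices to prove, for every $\epsilon$ and suitable $Q$ and $j$, that $|\lambda(f_1,\dots,f_{2k})|<\epsilon$ whenever some $f_m$ satisfies $\E(f_m\mid\cI_Q)=0$.

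Below, $\lambda$ is a $j$-joining with $j$ large in terms of $\epsilon$, the $\chi_a$ are eigenfunctions, and $Q$ and all constants $c,c',c_1,c_2>0$ depend only on $\epsilon,k,d$. Propositions~\ref{prop:seminorm} and~\ref{prop:exponential} give the following for every $\epsilon>0$.
\begin{itemize}
\item[(S)] If $|\lambda(f_1,\dots,f_{2k})|\ge\epsilon$, then for each $m$ we have $\mathcal U_s(f_m)\ge c$ for some $s$ with $2\le s=O(1)$.
\item[(E)] If $|\lambda(\chi_1,\dots,\chi_{2k})|\ge\epsilon$, then all the $\chi_a$ are $T^Q$-invariant.
\end{itemize}
We use only these two properties and the invariance of $\lambda$. They are symmetric in the coordinates, so we may assume that the distinguished function is $f_1$. For $1\le m\le2k$ consider the following statements, each asserted for every $\epsilon>0$.
\begin{itemize}
\item[(E$_m$)] If $|\lambda(f_1,\dots,f_{m-1},\chi_m,\dots,\chi_{2k})|\ge\epsilon$, then $\chi_m,\dots,\chi_{2k}$ are $T^Q$-invariant.
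\item[(R$_m$)] If $|\lambda(f_1,\dots,f_m,\chi_{m+1},\dots,\chi_{2k})|\ge\epsilon$, then $|\lambda(f_1,\dots,f_{m-1},\chi_m,\dots,\chi_{2k})|\ge c$ for some eigenfunction $\chi_m$.
\end{itemize}
Statement (E$_1$) is (E), and (E$_m$) and (R$_m$) together imply (E$_{m+1}$). We show below that (E$_m$) implies (R$_m$), so all these statements hold.

This will finish the proof. Indeed, if $|\lambda(f_1,\dots,f_{2k})|\ge\epsilon$, then (R$_{2k}$), \dots, (R$_2$) and (E$_2$) give $T^Q$-invariant eigenfunctions with $\lambda(f_1,\chi_2,\dots,\chi_{2k})\ne0$. This quantity is unchanged when $f_1$ is replaced by $T^{Qh}f_1$. By the mean ergodic theorem, $\E(f_1\mid\cI_Q)\ne0$.

Assume then (E$_m$) and the hypothesis of (R$_m$). Identify $X$ with the $m$-th coordinate of $(X^{2k},\lambda)$. Let $F$ be the tensor product of the functions in the other coordinates, and let $\Phi=\E_\lambda(F\mid X)$. Then $\int F\overline\Phi\,d\lambda=\|\Phi\|_2^2\ge\epsilon^2$, so $\mathcal U_s(\Phi)\ge c$ by (S). We claim that for $1\le t\le s-2$
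\begin{equation}\label{eq:lowering}
\mathcal U_{t+2}(\Phi)\ge c\quad\Longrightarrow\quad\mathcal U_{t+1}(\Phi)\ge c'.
\end{equation}
Iterating this and using \eqref{eq:U2} gives an eigenfunction $\chi_m$ for which $\int\Phi\chi_m\,d\mu=\int F\chi_m\,d\lambda$ is bounded below in modulus. That is (R$_m$).

To prove \eqref{eq:lowering}, fix $H$. Let $\kappa$ be the law of the difference of two samples from $\beta_H$, and let $\mathbf h=(h_1,\dots,h_t)$ have independent entries with law $\kappa$. Since $\mathcal U_{t+2}$ is an infimum, $c\le\E\,\mathcal U_2(\Delta_{\mathbf h}\Phi)$. By \eqref{eq:U2} there are eigenfunctions $\chi_{\mathbf h}$, with eigenvalues $\theta_{\mathbf h}$, and a set $\Lambda$ of probability at least $c/2$ such that
\begin{equation}\label{eq:correlation}
\int\Delta_{\mathbf h}\Phi\cdot\chi_{\mathbf h}\,d\mu\ge c/2\qquad(\mathbf h\in\Lambda).
\end{equation}
One factor of $\Delta_{\mathbf h}\Phi$ is $\cC^tT^{h_1+\dots+h_t}\Phi$. In this factor we may replace $\Phi$ by $F$ and integrate against $\lambda$. Each of the other factors is free of some $h_l$. Lemma~\ref{lem:box}, with $F_{\mathbf h}=\one_\Lambda(\mathbf h)\,\chi_{\mathbf h}\,\cC^tT^{h_1+\dots+h_t}F$, gives
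$$(c^2/4)^{2^t}\le\E_{\mathbf h^0,\mathbf h^1}\int\prod_{\omega\in\{0,1\}^t}\cC^{|\omega|}F_{\mathbf h^\omega}\,d\lambda .$$
The integrand vanishes unless all the $\mathbf h^\omega$ lie in $\Lambda$. Otherwise it is a tensor product with eigenfunctions in the coordinates $m,\dots,2k$, and the eigenvalue in coordinate $m$ is
$$\theta(\mathbf h^0,\mathbf h^1)=\sum_\omega(-1)^{|\omega|}\theta_{\mathbf h^\omega}.$$
By (E$_m$), with probability at least $c_1$ we have both $\mathbf h^0\in\Lambda$ and $Q\,\theta(\mathbf h^0,\mathbf h^1)=0$. So we can fix $\mathbf h^1$ and an eigenvalue $\theta_*$ such that $\theta(\mathbf h,\mathbf h^1)=\theta_*$ for all $\mathbf h$ in a subset of $\Lambda$ of probability at least $c_1Q^{-d}$.

Each term with $\omega\ne0$ in this equation is free of some $h_l$. By ergodicity, $\chi_{\mathbf h}$ is therefore, on this subset, a scalar multiple of a product $\prod_l\phi_{l,\mathbf h}$ of eigenfunctions, with $\phi_{l,\mathbf h}$ free of $h_l$. Now \eqref{eq:correlation} gives
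$$c_2\le\E\Big|\int\Delta_{\mathbf h}\Phi\prod_l\phi_{l,\mathbf h}\,d\mu\Big|^2=\E\int_{X\times X}\Delta_{\mathbf h}(\Phi\otimes\overline\Phi)\prod_l\phi_{l,\mathbf h}\otimes\overline{\phi_{l,\mathbf h}} .$$
Apply Lemma~\ref{lem:box} once more, and then \eqref{eq:monotone} with $|\widehat\kappa|^2\le|\widehat{\beta_H}|^2$:
$$c_2^{2^t}\le[\Phi\otimes\overline\Phi]_{\kappa,\dots,\kappa}\le[\Phi\otimes\overline\Phi]_{\beta_H,\dots,\beta_H}=\E\Big|\int\Delta_{\mathbf h}\Phi\,d\mu\Big|^2\le\E[\Delta_{\mathbf h}\Phi]_{\beta_H}.$$
The right side tends to $\mathcal U_{t+1}(\Phi)$ as $H\to\infty$, and $c_2$ does not depend on $H$. This proves \eqref{eq:lowering}.
\end{proof}

\section{Locally isometric embeddings}

The deduction of recurrence follows \cite{Bu}, with an energy increment in place of the measure increment used there.

\begin{proof}[Proof of Theorem~\ref{thm:recurrence}]
Let $\delta=\epsilon/(4Mk)$, and take $Q$ and $j$ from Theorem~\ref{thm:mean} with $\delta$ in place of $\epsilon$. Put $J=\lceil\delta^{-2}\rceil$ and $q=(Q^Jq_j)^2$.

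The functions $\phi_\nu=\E(\one_B\mid\cI_{Q^\nu})$ form a martingale, so $\|\phi_{\nu+1}-\phi_\nu\|_2\le\delta$ for some $0\le\nu<J$. Let $Q_*=Q^\nu$. The measure $\mu$ is the average of finitely many ergodic components $\mu'$ for $T^{Q_*}$, and $\phi_\nu=\mu'(B)$ almost everywhere for $\mu'$. Apply Theorem~\ref{thm:mean} to the action $T^{Q_*}$ on $(X,\mu')$, using the decomposition
$$\one_B-\mu'(B)=(\one_B-\phi_{\nu+1})+(\phi_{\nu+1}-\phi_\nu).$$
Telescoping over the $k$ functions gives, for the averages of this action,
\begin{equation}\label{eq:constant}
\limsup_{w(G)\to\infty}\|\cA_{j,G}(\one_B,\dots,\one_B)-\mu'(B)^k\|_{L^2(\mu')}\le k\big(\delta+\|\phi_{\nu+1}-\phi_\nu\|_{L^2(\mu')}\big).
\end{equation}

Let $V$ be $(q,N_0)$-admissible. Write $V_t=\{x_{t,0},\dots,x_{t,k}\}$, where for $t\ge2$ the point $x_{t,0}$ is the one shared with the earlier simplices. Let $\Gamma_t$ be the Gram matrix of the edges of $V_t$ at $x_{t,0}$. The diagonal entries of $\Gamma_t^{-1}$ are inverse squares of altitudes, so $w(\Gamma_t)\ge N_0^2/k$. The matrix $G_t=(Q_*q_j)^{-2}\Gamma_t$ is integral. Take independent random simplices $(v_a^{(t)})$ from \eqref{eq:simplex} for the matrices $G_t$, and define
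$$\iota(x_{1,0})=0,\qquad\iota(x_{t,a})=\iota(x_{t,0})+Q_*v_a^{(t)} .$$
This map is isometric on each $V_t$. Given the matrices $A,A',D$ and the variable $y_0$, the vector $v_a$ determines $y_a$. So a new vertex lands on a given earlier one with probability at most $1/R$, and $\iota$ is injective with probability $1-o(1)$ as $N_0\to\infty$.

In $\E\,\mu'\big(\bigcap_vT^{-\iota(v)}B\big)$, average first over the last simplex. This produces a translate of $\cA_{j,G_M}(\one_B,\dots,\one_B)$ by an element of $Q_*\Z^d$, which we replace by $\mu'(B)^k$ using \eqref{eq:constant}. Remove the other simplices in the same way, and then average over $\mu'$. By Jensen's inequality,
$$\E\,\mu\Big(\bigcap_{v\in V}T^{-\iota(v)}B\Big)\ge\mu(B)^{Mk+1}-2Mk\delta-o(1)=\mu(B)^{|V|}-\epsilon/2-o(1).$$
For large $N_0$, some injective $\iota$ therefore has the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
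Put $t_{ba}=t_{ab}$. If $c\in\R^{k+1}$ and $\sum_ac_a=0$, then
$$-\frac12\sum_{a\ne b}t_{ab}c_ac_b=\frac N2\|c\|^2-\frac12\sum_{a\ne b}(t_{ab}-N)c_ac_b\ge\frac N4\|c\|^2 .$$
So the $t_{ab}$ are the squared edge lengths of a simplex with altitudes at least $\sqrt N/2$, and Theorem~\ref{thm:main} applies.
\end{proof}

\appendix
\section{The hypotheses of the main theorem}\label{sec:examples}

\begin{prop}
Theorem~\ref{thm:main} is false for $d\le k+2$, even when $B=\Z^d$.
\end{prop}

\begin{proof}
Take the simplex with Gram matrix $L^2\operatorname{diag}(1,\dots,1,7)$, where $L$ is a large multiple of $q$. Its altitudes are at least $L/\sqrt k$. If it had a copy in $\Z^{k+2}$, then by Witt's cancellation theorem $7$ would be a sum of three rational squares, which it is not.
\end{proof}

\begin{prop}
Let $k\ge2$ and $d\ge1$. There is $B\subset\Z^d$ of positive density with the following property. For all $q$ and $N$, some $k$-simplex has no congruent copy in $B$, although its squared edge lengths lie in $q\Z$ and every nonzero integer combination of its edge vectors has length at least $N$.
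\end{prop}

\begin{proof}
Fix an irrational $\alpha$ and let $B=\{x\in\Z^d:\tn{\alpha x}<1/(16\sqrt d)\}$. Let $L\ge N$ be a multiple of $q$, and put $\eta=1/(16L\sqrt d)$. Choose $m_2\ge1$ with $\tn{\alpha m_2}<\eta$, and then $m_1\equiv1\pmod{m_2}$ with $\tn{\alpha m_1-1/(2L)}<\eta$. As $m_1$ and $m_2$ are coprime, $L(m_1e_1+m_2e_2)$ is the first vector of a basis of $L\Z^k$. Take the simplex whose vertices are $0$ and this basis.

A congruent copy $x_0,\dots,x_k\in B$ would induce an isometric embedding of $L\Z^k$ in $\Z^d$. So $x_1-x_0=m_1w_1+m_2w_2$ for some $w_1,w_2\in\Z^d$ of length $L$. Modulo $1$, each coordinate of $\alpha(x_1-x_0)$ is within $2L\eta=1/(8\sqrt d)$ of the same coordinate of $w_1/(2L)$, a vector of length $1/2$. Hence $\tn{\alpha(x_1-x_0)}\ge3/(8\sqrt d)$, which is impossible for $x_0,x_1\in B$.
\end{proof}

\end{document}
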